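\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tG}{\widetilde{G}}
\newcommand{\rc}[1]{\mu^{\mathrm{RC}}_{#1,w,q}}
\newcommand{\forest}[1]{\mu^{\mathrm{F}}_{#1,\lambda}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bpsi}{\bar\psi}

\begin{document}

\title{The bunkbed problem for Potts models and for forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kasteleyn's bunkbed conjecture fails for percolation, but H\"aggstr\"om proved it for the random cluster measure with $q=2$. We prove it, for all graphs and all edge weights, whenever $q$ is a sum of two powers of two. This includes $q=5,6,8,9,10,12$, and gives the Messager--Miracle-Sol\'e inequalities for these Potts models. On graphs of treewidth at most $k$, we prove the conjecture for every real $q\ge 16^{k+2}$.

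We also show that the bunkbed conjecture for the arboreal gas, due to Ayyer, Linusson and Ravichandran, is false for every value of the edge weight.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

When a plausible conjecture turns out to be false, one would like to know how much of the intuition behind it was sound. The bunkbed conjecture of Kasteleyn~\cite[Remark~5]{BK} says that in a random graph with two identical floors, a vertex is easier to reach from its own floor than from the other one. For independent edges this is now known to be wrong. The question makes sense for the whole family of random cluster measures, however, and we will see that for infinitely many of them Kasteleyn's intuition is right.

\begin{definition}
Let $G=(V,E)$ be a finite graph. Its \emph{bunkbed graph} $\tG$ has two vertices $x_1,x_2$ for each $x\in V$. It has two \emph{horizontal} edges $x_1y_1,x_2y_2$ for each $xy\in E$, and a \emph{vertical} edge $x_1x_2$ for each $x\in V$.
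\end{definition}

We give both copies of $e\in E$ the same weight $w_e\ge0$, and we give the vertical edge at $x$ a weight $w_x\geq0$.

\begin{definition}
For $q>0$, the \emph{random cluster measure} on sets $S$ of edges of $\tG$ is
\[
\rc{\tG}(S)=\frac1Z\,q^{\kappa(S)}\prod_{e\in S}w_e,
\]
where $\kappa(S)$ counts connected components, including isolated vertices.
\end{definition}

The usual measure with parameter $p$ has all weights equal to $p/(1-p)$. Letting $w_x\to\infty$ amounts to identifying $x_1$ with $x_2$, and we then call $x$ a \emph{post}. The following is the weighted form of a problem of Ayyer, Linusson and Ravichandran~\cite[Problem~1.4]{ALR}.

\begin{problem}
\label{prob:main}
For which $q$ does the inequality
\begin{equation}
\label{bunkbed}
\rc{\tG}(u_1\leftrightarrow v_1)\ \ge\ \rc{\tG}(u_1\leftrightarrow v_2)
\end{equation}
hold for all graphs $G$, all weights and all $u,v\in V$?
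\end{problem}

H\"aggstr\"om~\cite{Hag} proved \eqref{bunkbed} for $q=2$. Gladkov, Pak and Zimin~\cite{GPZ}, using a hypergraph of Hollom~\cite{Hol}, disproved it for $q=1$, and their example was extended to $0.56<q<1.43$ in \cite[Theorem~1.6]{ALR}. For general $q$, the positive results in \cite{ALR} concern complete graphs, complete bipartite graphs and the limit $p\uparrow1$. Our main result gives infinitely many values of $q$ for which no assumption on the graph or the weights is needed.

\begin{theorem}
\label{thm:main}
Let $q=2^a+2^b$, where $a,b\ge0$ are integers. Then \eqref{bunkbed} holds for every finite graph, all weights, every set of posts and all $u,v$.
\end{theorem}

Taking $a=b$ covers every power of two greater than one. For $q=3$ and $q=4$ our argument is close to classical ones for spin-one and Ashkin--Teller variables, so the interest of the theorem lies in the values
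\[
q=5,\ 6,\ 8,\ 9,\ 10,\ 12,\ 16,\ 17,\ 18,\ 20,\ 24,\ 32,\ \dots
\]

When $q$ is not an integer there are no spins to work with. We can nevertheless pass from the powers of two to all large real $q$, at a cost that depends on the treewidth and not on the size of the graph.

\begin{theorem}
\label{thm:treewidth}
Let $G$ have treewidth at most $k$, and let $q\ge16^{k+2}$ be real. Then \eqref{bunkbed} holds for all weights, every set of posts and all $u,v$.
\end{theorem}

Some condition on $q$ is necessary. The basic counterexample in \cite{GPZ} is a path joined to three posts, and has treewidth at most four.

At the other end of the family is the \emph{arboreal gas measure} $\forest{\tG}$, which gives a forest $F$ probability proportional to $\lambda^{|F|}$. It is the limit of the random cluster measure as $q\to0$ with all weights equal to $\lambda q$. The central conjecture of \cite{ALR}, their Conjecture~1.7, is that the bunkbed inequality holds in this limit. They prove it for each fixed graph when $\lambda$ is large enough. We show that no $\lambda$ works for all graphs.

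\begin{theorem}
\label{thm:forest}
For every $\lambda>0$ there is a connected simple graph $G$, with vertices $u,v$, such that
\[
\forest{\tG}(u_1\leftrightarrow v_1)<\forest{\tG}(u_1\leftrightarrow v_2).
\]
In particular, the bunkbed inequality fails for uniformly random forests.
\end{theorem}

Section~\ref{sec:background} recalls the spin representations of the two measures. The rest of the paper is organized as follows.

\begin{enumerate}
\item We prove Theorem~\ref{thm:main} in Section~\ref{sec:potts}. The use of sums and differences of duplicated spins is classical~\cite{Gin,Leb,MMS,Sch}. We split the colours into two elementary abelian $2$-groups and give the differences opposite signs on the two parts. A similar splitting into two parts is used for three- and four-component rotators in \cite{Dun,KPV}. We deduce monotonicity of the two-point function on $\mathbb Z^d$.

\item We prove Theorem~\ref{thm:treewidth} in Section~\ref{sec:treewidth}, by counting configurations of vectors over $\F_2$ and interpolating in $q$. This kind of interpolation underlies the tensor categories of Knop~\cite{Kno}, and the statement is analogous to the bound on real chromatic roots in terms of treewidth~\cite{Tho}.

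\item We prove Theorem~\ref{thm:forest} in Section~\ref{sec:forest}. As in \cite{Hol,GPZ}, the graph is a path joined to posts, and the posts are enforced by pendant vertices. The sign is decided by a $4\times4$ transfer matrix, and no computer calculation is needed.
\end{enumerate}

These results do not settle Problem~\ref{prob:main} completely. In particular, we do not decide the case $q=7$, nor whether the threshold in Theorem~\ref{thm:treewidth} can be made independent of $k$.

\section{Background}
\label{sec:background}

\subsection{Notation}
We write $\one[\,\cdot\,]$ for an indicator, and $\delta(c,c')=\one[c=c']$. Since \eqref{bunkbed} is preserved under limits, it suffices to prove Theorems~\ref{thm:main} and~\ref{thm:treewidth} for finite weights. We may also assume that $u\neq v$. With the graph and weights fixed, put
\[
B(q)=Z\left(\rc{\tG}(u_1\leftrightarrow v_1)-\rc{\tG}(u_1\leftrightarrow v_2)\right).
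\]
This is a polynomial in $q$.

\subsection{The Potts model}
Let $q\ge2$ be an integer and let $\Omega$ be a set of $q$ colours. A colouring of $\tG$ is a pair $\sigma,\tau\in\Omega^V$, one for each floor. Its Potts weight is
\begin{equation}
\label{potts weight}
W(\sigma,\tau)=\prod_{x\in V}\big(1+w_x\delta(\sigma_x,\tau_x)\big)
\prod_{e=xy\in E}\big(1+w_e\delta(\sigma_x,\sigma_y)\big)\big(1+w_e\delta(\tau_x,\tau_y)\big).
\end{equation}
These weights sum to $Z$. Moreover, a Potts colouring is obtained from the random cluster measure by colouring the components independently and uniformly~\cite[Section~1.4]{Gri}. Two vertices $i,j$ of $\tG$ therefore have the same colour with probability $q^{-1}+(1-q^{-1})\rc{\tG}(i\leftrightarrow j)$. Setting
\[
O(\sigma,\tau)=\delta(\sigma_u,\sigma_v)+\delta(\tau_u,\tau_v)-\delta(\sigma_u,\tau_v)-\delta(\tau_u,\sigma_v)
\]
and using the symmetry between the floors, we get
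\begin{equation}
\label{potts formula}
2(1-q^{-1})B(q)=\sum_{\sigma,\tau}O(\sigma,\tau)W(\sigma,\tau).
\end{equation}

\subsection{Forests and Grassmann variables}
\label{sec:grassmann}
The following representation of forests is due to Caracciolo, Jacobsen, Saleur, Sokal and Sportiello~\cite{CJSSS}; see also \cite{CSS,BCHS}. We include the short verification of what we need.

To each vertex $i$ attach two generators $\psi_i,\bpsi_i$, all of which anticommute. Put
\[
n_i=\bpsi_i\psi_i,\qquad f_{ij}=(\bpsi_i-\bpsi_j)(\psi_i-\psi_j)-n_in_j.
\]
These elements are even, hence central, and $f_{ii}=0$. Any element of the algebra can be written uniquely as $F=F_0+F_1\psi_i+F_2\bpsi_i+F_3n_i$, where $F_0,\dots,F_3$ do not involve the vertex $i$. Define $\E_i[F]=F_0+F_3$. The maps $\E_i$ commute, and we write $\E$ for their composition over all vertices. Checking the four cases $F=1,\psi_i,\bpsi_i,n_i$ gives
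\begin{equation}
\label{contraction}
\E_i[f_{ij}F]=F\big|_{\psi_i=\psi_j,\ \bpsi_i=\bpsi_j}\qquad(i\ne j).
\end{equation}

\begin{lemma}
\label{lem:forest}
For any list of edges $e_1,\dots,e_k$, with loops and repetitions allowed, $\E[f_{e_1}\cdots f_{e_k}]$ is $1$ if the edges form a forest and $0$ otherwise. This remains true if we set $\psi_o=\bpsi_o=0$ at one vertex $o$.
\end{lemma}

\begin{proof}
If $e_1$ is a loop, the product vanishes. Otherwise write $e_1=ij$ with $i\neq o$. By \eqref{contraction}, applying $\E_i$ contracts this edge. Now use induction on $k$.
\end{proof}

A \emph{supervector} is a triple $a=(a_0;\alpha,\bar\alpha)$ with $a_0$ even and $\alpha,\bar\alpha$ odd. For $b=(b_0;\beta,\bar\beta)$, put
\[
a\cdot b=a_0b_0+\bar\alpha\beta+\bar\beta\alpha.
\]
This product is symmetric, and bilinear over the even elements. The spin at $i$ is the supervector $s_i=(1-n_i;\psi_i,\bpsi_i)$. Direct expansion gives $s_i\cdot s_j=1-f_{ij}$, and in particular $s_i\cdot s_i=1$. If $a$ and $b$ do not involve $i$, then
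\begin{equation}
\label{moments}
\E_i[a\cdot s_i]=0,\qquad \E_i[(a\cdot s_i)(b\cdot s_i)]=-a\cdot b.
\end{equation}
For the second identity, the terms of even degree in $\psi_i,\bpsi_i$ are $a_0b_0(1-2n_i)-n_i(\bar\alpha\beta+\bar\beta\alpha)$.

Adding the edge $ij$ to a forest creates a cycle exactly when $i$ and $j$ are connected. So Lemma~\ref{lem:forest} gives, for any edge weights $\lambda_e$,
\begin{equation}
\label{two point}
\sum_{F\text{ forest}}\one[i\leftrightarrow j]\prod_{e\in F}\lambda_e=\E\Big[(s_i\cdot s_j)\prod_e(1+\lambda_ef_e)\Big].
\end{equation}

\section{Sums of two powers of two}
\label{sec:potts}

\subsection{The bunkbed inequality}
Let $q=2^a+2^b$. We take the set of colours to be the disjoint union
\[
\Omega=\Omega_+\sqcup\Omega_-,\qquad \Omega_+=\F_2^a,\quad\Omega_-=\F_2^b.
\]
Let $\mathcal G_\pm$ be the set of characters of the additive group $\Omega_\pm$, including the trivial one. Each takes values in $\{1,-1\}$, and we extend it by zero to the other part of $\Omega$. Put $\mathcal G=\mathcal G_+\cup\mathcal G_-$, and let $c_g=1/|\Omega_\pm|$ for $g\in\mathcal G_\pm$. Orthogonality of characters gives
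\begin{equation}
\label{delta}
\delta(c,c')=\sum_{g\in\mathcal G}c_g\,g(c)g(c')\qquad(c,c'\in\Omega).
\end{equation}

Define the following functions of a pair of colours $(\sigma,\tau)\in\Omega^2$:
\[
\Delta=\delta(\sigma,\tau),\qquad S_g=g(\sigma)+g(\tau),\qquad
D_g=\begin{cases}g(\sigma)-g(\tau),&g\in\mathcal G_+,\\ g(\tau)-g(\sigma),&g\in\mathcal G_-.\end{cases}
\]
A \emph{monomial} is a finite, possibly empty, product of these functions. The opposite signs in the definition of $D_g$ are chosen to make the next lemma true.

\begin{lemma}
\label{lem:site}
Every monomial $M$ satisfies $\sum_{(\sigma,\tau)\in\Omega^2}M(\sigma,\tau)\ge0$.
\end{lemma}

\begin{proof}
Exchanging $\sigma$ and $\tau$ fixes $\Delta$ and $S_g$, and negates $D_g$. The sum therefore vanishes if $M$ has an odd number of factors of type $D$. Assume that this number is even. We show that the sum over each of the four sets $\Omega_\pm\times\Omega_\pm$ is nonnegative.

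On $\Omega_+\times\Omega_-$ we have $\Delta=0$, and
\[
S_g=D_g=g(\sigma)\quad(g\in\mathcal G_+),\qquad S_g=D_g=g(\tau)\quad(g\in\mathcal G_-).
\]
So $M$ is either zero or a character of the group $\Omega_+\times\Omega_-$, and its sum is nonnegative. The sum over $\Omega_-\times\Omega_+$ is the same, because $M$ is symmetric.

On $\Omega_+\times\Omega_+$, every factor indexed by $\mathcal G_-$ vanishes. Write $\tau=\sigma+z$. For $g\in\mathcal G_+$ we have
\[
S_g=g(\sigma)(1+g(z)),\qquad D_g=g(\sigma)(1-g(z)),\qquad\Delta=\one[z=0].
\]
Since $g(z)=\pm1$, the monomial is a character of $\sigma$ times a nonnegative function of $z$. Summing over $\sigma$ first gives a nonnegative result. The same argument applies on $\Omega_-\times\Omega_-$. There each factor of type $D$ carries an additional minus sign, and these signs cancel in pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
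Let $\mathcal K$ be the set of nonnegative linear combinations of functions $\prod_{x\in V}M_x(\sigma_x,\tau_x)$, where each $M_x$ is a monomial. It is closed under sums and products. By Lemma~\ref{lem:site}, applied at each vertex, every member of $\mathcal K$ has a nonnegative sum over all colourings.

Write $S_g(x)$ and $D_g(x)$ for the values at $(\sigma_x,\tau_x)$. For an edge $e=xy$, the identity \eqref{delta} gives
\[
H_e:=\delta(\sigma_x,\sigma_y)+\delta(\tau_x,\tau_y)=\frac12\sum_{g\in\mathcal G}c_g\big(S_g(x)S_g(y)+D_g(x)D_g(y)\big).
\]
It also gives
\[
O=\sum_{g\in\mathcal G}c_g\,D_g(u)D_g(v).
\]
In both formulas the sign in the definition of $D_g$ occurs twice and cancels. Hence $H_e$ and $O$ belong to $\mathcal K$. Let $J_e=\log(1+w_e)\ge0$. Then \eqref{potts weight} becomes
\[
O\,W=\sum_{r\ge0}\frac1{r!}\;O\,\Big(\sum_{e\in E}J_eH_e\Big)^r\prod_{x\in V}\big(1+w_x\Delta(\sigma_x,\tau_x)\big).
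\]
Every term of this series belongs to $\mathcal K$. So the right hand side of \eqref{potts formula} is nonnegative, and $B(q)\ge0$.
\end{proof}

\subsection{The two-point function on \texorpdfstring{$\mathbb Z^d$}{Zd}}
Give all edges of $\mathbb Z^d$ the same weight $w$, and let $q\ge1$. By the FKG inequality, $\rc{\Lambda}(0\leftrightarrow x)$ increases with the finite subgraph $\Lambda$. Its limit $\theta(x)$ as $\Lambda\uparrow\mathbb Z^d$ is the two-point function with free boundary conditions; see \cite[Chapters~3--5]{Gri}. For the Ising model, the following inequalities are those of Messager and Miracle-Sol\'e~\cite{MMS} and Schrader~\cite{Sch}. We write $\mathbf e_i$ for the unit vectors.

\begin{corollary}
Let $q=2^a+2^b$. For all $d\geq1$ and $w\ge0$,
\begin{align*}
\theta(x)&\ge\theta(x+\mathbf e_i)&&\text{if }x_i\ge0,\\
\theta(x)&\ge\theta(x+\mathbf e_i-\mathbf e_j)&&\text{if }x_i\ge x_j\text{ and }i\neq j.
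\end{align*}
Consequently, $\theta(x)\ge\theta(y)$ whenever $\|x\|_1\le\|y\|_\infty$.
\end{corollary}

\begin{proof}
For the first inequality, take $\Lambda$ symmetric under reflection in the hyperplane $\{y:y_i=x_i+1/2\}$. Then $\Lambda$ is the bunkbed graph of the half that contains $0$ and $x$. The vertical weights are $w$ next to the hyperplane and $0$ elsewhere. The mirror image of $x$ is $x+\mathbf e_i$, so we apply Theorem~\ref{thm:main} and let $\Lambda\uparrow\mathbb Z^d$.

For the second, use the hyperplane $\{y:y_i-y_j=x_i-x_j+1\}$, and make its vertices posts. An edge inside the hyperplane is replaced by two parallel edges, one on each floor, of weight $\sqrt{1+w}-1$. This does not change any connection probability.

Finally, the two inequalities and the symmetries of the lattice give
\[
\theta(x)\ge\theta(\|x\|_1\mathbf e_1)\ge\theta(\|y\|_\infty\mathbf e_1)\ge\theta(y).\qedhere
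\]
\end{proof}

\section{Real values of \texorpdfstring{$q$}{q} and bounded treewidth}
\label{sec:treewidth}

A polynomial that is nonnegative at the powers of two can be negative between them. We will write $B(2^m)$ as a sum of nonnegative terms, each of which stays nonnegative when $2^m$ is replaced by a large real number.

\subsection{A sum over flows}
Let $q=2^m$ and $\Omega=\F_2^m$. We call the elements of $\Omega$ \emph{vectors} and the elements of its dual space \emph{covectors}, and we write $\langle\chi,b\rangle\in\F_2$ for the pairing. Thus
\[
\one[y=0]=q^{-1}\sum_\chi(-1)^{\langle\chi,y\rangle}.
\]
Substitute $\tau_x=\sigma_x+b_x$ in \eqref{potts weight}. The two factors belonging to $e=xy$ have product $\sum_\chi(-1)^{\langle\chi,\sigma_x+\sigma_y\rangle}A_e(\chi,b)$, where
\[
A_e(\chi,b)=\one[\chi=0]+\frac{2w_e}{q}\,\one[\langle\chi,b_x\rangle=\langle\chi,b_y\rangle]+\frac{w_e^2}{q}\,\one[b_x=b_y].
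\]
Let $G^*=(V,E^*)$ be $G$ with a new edge $e_*=uv$. The observable $O$ has an expansion of the same form on this edge, with
\[
A_{e_*}(\chi,b)=\frac1q\big(1-(-1)^{\langle\chi,b_u\rangle}\big)\big(1-(-1)^{\langle\chi,b_v\rangle}\big)
=\frac4q\,\one[\langle\chi,b_u\rangle=\langle\chi,b_v\rangle=1].
\]
Call a family of covectors $(\chi_e)_{e\in E^*}$ a \emph{flow} if $\sum_{e\ni x}\chi_e=0$ at every vertex $x$. Summing over $\sigma$ in \eqref{potts formula} leaves only the flows, and gives
\begin{equation}
\label{flow formula}
2(1-q^{-1})B(q)=q^{|V|}\sum_{b\in\Omega^V}\ \sum_{\chi\text{ flow}}\ \prod_{x\in V}\big(1+w_x\one[b_x=0]\big)\prod_{e\in E^*}A_e(\chi_e,b).
\end{equation}

\subsection{Counting by local type}
Consider a finite set of variables, each designated as a vector or a covector. The \emph{type} of an assignment of values records which sets of vectors sum to zero, which sets of covectors sum to zero, and all pairings between them. The possible types form a finite set that does not grow with $m$.

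Suppose now that the variables are covered by sets $\Lambda_t$, indexed by the nodes $t$ of a rooted tree, and that the nodes containing any one variable form a subtree. The \emph{profile} of an assignment is the list of its types on the sets $\Lambda_t$. A profile that occurs for one $m$ occurs for all larger $m$, by padding with zero coordinates.

\begin{lemma}
\label{lem:types}
Suppose that $|\Lambda_t|\le\ell$ for all $t$, and let $\pi$ be a profile that occurs for some $m$. There is a polynomial $N_\pi$ such that, for all large $m$, exactly $N_\pi(2^m)$ assignments have profile $\pi$. Moreover, $N_\pi(q)\ge0$ for all real $q\ge2^{\ell-1}$.
\end{lemma}

\begin{proof}
For a variable $z$, let $t(z)$ be the node closest to the root that contains it. Order the variables by increasing depth of $t(z)$, breaking ties arbitrarily. We assign their values in this order, requiring at each stage that the assigned part of every $\Lambda_t$ has the type prescribed by $\pi$.

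Let $P$ be the set of variables in $\Lambda_{t(z)}$ that precede $z$. Suppose that an earlier variable $y$ lies in a set $\Lambda_s$ together with $z$. Then $t(z)$ is on the path from $s$ to $t(y)$, so $y\in P$. The types in $\pi$ agree on overlaps, because $\pi$ occurs. Hence the only requirement on $z$ is that $P\cup\{z\}$ has its prescribed type.

By symmetry we may assume that $z$ is a vector. If the prescribed type makes $z$ a sum of vectors in $P$, possibly the empty sum, there is exactly one choice. Otherwise, the requirement is that $z$ has the prescribed pairings with the covectors in $P$ and lies outside the span of the vectors in $P$.

In the latter case, let $i$ be the rank of the vectors in $P$ and $j$ the rank of the covectors. The prescribed pairings respect the linear relations among the covectors, again because $\pi$ occurs. So they define an affine subspace with $2^{m-j}$ points. The number $c$ of these points that lie in the span is determined by the prescribed type, and $c\le2^i$. There are therefore
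\[
2^{-j}q-c
\]
choices for $z$, where $q=2^m$, whatever the earlier choices were.

We let $N_\pi$ be the product of these factors. Since $i+j\le|P|\le\ell-1$, each factor is nonnegative for real $q\ge2^{\ell-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:treewidth}]
Adding $u$ to every bag of a tree decomposition of $G$ gives one of $G^*$, with bags $V_t$ of size at most $k+2$. Root the tree, and assign each edge of $G^*$ to a node whose bag contains both of its ends. By duplicating nodes, we may assume that each node has at most two children and is assigned at most one edge.

The flow condition at a vertex of large degree involves many variables, so we introduce partial sums. For $x\in V_t$, let $\varphi_{t,x}$ be the sum of $\chi_e$ over the edges at $x$ that are assigned to $t$ or to a descendant of $t$. These covectors are uniquely determined by the equations
\begin{equation}
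\label{partial sums}
\varphi_{t,x}=\sum_{\substack{s\text{ child of }t\\x\in V_s}}\varphi_{s,x}+\sum_{\substack{e\text{ assigned to }t\\e\ni x}}\chi_e.
\end{equation}
The flow condition at $x$ says that $\varphi_{t,x}=0$, where $t$ is the node closest to the root with $x\in V_t$.

Let $\Lambda_t$ consist of
\begin{itemize}
\item the variables $b_x$ and $\varphi_{t,x}$, for $x\in V_t$;
\item the variables $\varphi_{s,x}$, for $s$ a child of $t$ and $x\in V_s$;
\item the variable $\chi_e$, if an edge $e$ is assigned to $t$.
\end{itemize}
Each variable occupies a subtree, and $|\Lambda_t|\le4(k+2)+1$.

The profile determines whether \eqref{partial sums} and the flow conditions hold. It also determines every indicator in \eqref{flow formula}. Grouping the terms by profile, we obtain
\begin{equation}
\label{profile formula}
2(1-q^{-1})B(q)=q^{|V|}\sum_\pi C_\pi(q^{-1})\,N_\pi(q)
\end{equation}
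for $q=2^m$ and all large $m$. Here the sum is finite, and each $C_\pi$ is a polynomial with nonnegative coefficients that does not depend on $m$.

Both sides of \eqref{profile formula} are Laurent polynomials in $q$, so the identity holds for all real $q>0$. By Lemma~\ref{lem:types}, its right hand side is nonnegative for $q\ge2^{4(k+2)}$.
\end{proof}

\section{The bunkbed conjecture for forests}
\label{sec:forest}

We first construct a weighted counterexample with posts, and then remove the weights and the posts.

\subsection{A path joined to posts}
Let $T$ be a set of posts with a distinguished element $o$, and let $t_1\cdots t_n$ be a word in $T$. Take a path $x^1,\dots,x^n$ whose edges have weight $\gamma$, and join $x^i$ to $t_i$ by an edge of weight $\lambda$. Take two copies of this graph and identify them along $T$. There are no vertical edges on the path. With $u=x^1$ and $v=x^n$, let
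\[
R(\gamma)=\sum_{F\text{ forest}}\big(\one[u_1\leftrightarrow v_1]-\one[u_1\leftrightarrow v_2]\big)\,\mathrm{wt}(F),
\]
where $\mathrm{wt}(F)$ is the product of the edge weights.

We use the notation of Section~\ref{sec:grassmann} and set $\psi_o=\bpsi_o=0$, so that $s_o=(1;0,0)$. For $t\in T$, define an operator on supervectors by
\[
\Pi_tb=b-(s_t\cdot b)\,s_t.
\]
Since $s_t\cdot s_t=1$, we have $\Pi_t^2=\Pi_t$. Let $*$ be one additional isolated vertex.

\begin{lemma}
\label{lem:path}
As $\gamma\to0$,
\[
R(\gamma)=\gamma^{n-1}\,\E\big[s_*\cdot(I+\lambda\Pi_{t_1})\cdots(I+\lambda\Pi_{t_n})s_*\big]+O(\gamma^n).
\]
\end{lemma}

\begin{proof}
Put
\begin{gather*}
d_i=s_{x^i_1}-s_{x^i_2},\qquad h_i=(1+\lambda f_{x^i_1t_i})(1+\lambda f_{x^i_2t_i}),\\
g_i=(1+\gamma f_{x^i_1x^{i+1}_1})(1+\gamma f_{x^i_2x^{i+1}_2}).
\end{gather*}
By \eqref{two point} and the symmetry between the floors,
\[
2R(\gamma)=\E\Big[(d_1\cdot d_n)\prod_{i=1}^nh_i\prod_{i=1}^{n-1}g_i\Big].
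\]

Fix $i<n$, and exchange the two copies of $x^j$ for all $j>i$. This preserves $\E$, all the $h_j$, and all the $g_j$ with $j\ne i$. It negates $d_1\cdot d_n$, and it turns $g_i$ into
\[
g_i'=(1+\gamma f_{x^i_1x^{i+1}_2})(1+\gamma f_{x^i_2x^{i+1}_1}).
\]
So we may replace $g_i$ by
\[
\tfrac12(g_i-g_i')=-\tfrac\gamma2\,d_i\cdot d_{i+1}+O(\gamma^2).
\]
This expression is preserved by the exchanges belonging to the other values of $i$, so we can make the replacement for every $i$ in turn. By \eqref{moments}, we also have $d_1\cdot d_n=-\E_*[(s_*\cdot d_1)(d_n\cdot s_*)]$. Hence
\begin{equation}
\label{chain}
2R(\gamma)=-\Big(-\frac\gamma2\Big)^{n-1}\E\Big[(s_*\cdot d_1)(d_1\cdot d_2)\cdots(d_n\cdot s_*)\prod_ih_i\Big]+O(\gamma^n).
\end{equation}

Now let $t=t_i$, and let $a,b$ be supervectors that involve neither copy of $x^i$. For either copy $x$, equations \eqref{contraction} and \eqref{moments} give
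\begin{align*}
\E_x[1+\lambda f_{xt}]&=1+\lambda,\\
\E_x[(1+\lambda f_{xt})(a\cdot s_x)]&=\lambda\,a\cdot s_t,\\
\E_x[(1+\lambda f_{xt})(a\cdot s_x)(b\cdot s_x)]&=-a\cdot b+\lambda(a\cdot s_t)(b\cdot s_t).
\end{align*}
It follows that
\begin{align*}
\E_{x^i_1}\E_{x^i_2}[h_i\,(a\cdot d_i)(d_i\cdot b)]
&=2(1+\lambda)\big(-a\cdot b+\lambda(a\cdot s_t)(b\cdot s_t)\big)-2\lambda^2(a\cdot s_t)(b\cdot s_t)\\
&=-2\,a\cdot(I+\lambda\Pi_t)b.
\end{align*}
Applying this in \eqref{chain} for $i=n,n-1,\dots,1$ proves the lemma.
\end{proof}

\subsection{A word with the wrong sign}
Take $T=\{o,y_1,z_1,\dots,y_N,z_N\}$, where the subscripts now label distinct posts. Consider the word
\begin{equation}
\label{word}
(o\,y_1z_1)(o\,y_2z_2)\cdots(o\,y_Nz_N)\ (o\,z_1y_1)(o\,z_2y_2)\cdots(o\,z_Ny_N)\ o.
\end{equation}
It goes around $N$ triangles at $o$, and then goes around each of them backwards, taking the triangles in the same order.

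\begin{lemma}
\label{lem:word}
Let $t_1\cdots t_r$ be the word \eqref{word}. Then
\[
\E[s_*\cdot\Pi_{t_1}\cdots\Pi_{t_r}s_*]=3\cdot8^N-10^N.
\]
\end{lemma}

\begin{proof}
The image of $\Pi_o$ consists of the supervectors $b=(0;\alpha,\bar\alpha)$, which we regard as columns $(\alpha,\bar\alpha)^{\mathsf T}$. For distinct posts $y,z\ne o$, we have
\[
\Pi_y\Pi_zb=b-(s_y\cdot b)s_y-(s_z\cdot b)s_z+(s_y\cdot s_z)(s_z\cdot b)s_y.
\]
Using $s_z\cdot b=\bpsi_z\alpha+\bar\alpha\psi_z$, we find that $(s_z\cdot b)\Pi_os_z=-n_zb$, and similarly for $y$. We also find that $(s_z\cdot b)\Pi_os_y=Q(y,z)b$, where
\[
Q(y,z)=\begin{pmatrix}-\bpsi_z\psi_y&-\psi_y\psi_z\\ \bpsi_y\bpsi_z&-\bpsi_y\psi_z\end{pmatrix}.
\]
The entries of $Q(y,z)$ are annihilated by $n_y$ and by $n_z$, so
\[
(s_y\cdot s_z)Q(y,z)=(1+\bpsi_y\psi_z+\bpsi_z\psi_y)Q(y,z)=Q(y,z)+n_yn_zI.
\]
Thus $\Pi_o\Pi_y\Pi_z$ acts on the image of $\Pi_o$ as the matrix
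\[
U(y,z)=(1+n_y)(1+n_z)I+Q(y,z).
\]
Its entries are even, and so they commute with each other.

Put
\[
X=U(y_1,z_1)\cdots U(y_N,z_N),\qquad Y=U(z_1,y_1)\cdots U(z_N,y_N).
\]
The product of projections in the lemma is $XY\Pi_o$. For any $2\times2$ matrix $M$ with even entries, $s_*\cdot M\Pi_os_*=(\operatorname{tr}M)\,n_*$. So the quantity we want is
\[
\E[\operatorname{tr}(XY)]=\operatorname{tr}\big(P\,\E[X\otimes Y]\big),
\]
where $P$ exchanges the two factors of $\mathbb R^2\otimes\mathbb R^2$.

We next compute $\E[U(y,z)\otimes U(z,y)]$. The two scalar parts contribute $\E[(1+2n_y)(1+2n_z)]=9$. The terms containing just one $Q$ have odd degree at $y$, and contribute nothing. A product $Q(y,z)_{ij}Q(z,y)_{kl}$ is nonzero only when it contains all four generators. This happens exactly when $i=l$ and $j=k$, and in each of these four cases the product is $-n_yn_z$. Therefore
\[
\E[U(y,z)\otimes U(z,y)]=9I-P.
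\]

Different triangles involve disjoint sets of generators, so $\E[X\otimes Y]=(9I-P)^N$. The eigenvalues of $P$ are $1,1,1,-1$, and hence $\operatorname{tr}\big(P(9I-P)^N\big)=3\cdot8^N-10^N$.
\end{proof}

For $N=5$, this number is $98304-100000<0$.

\subsection{Removing the weights and the posts}
We will use two elementary rules for forests. Parallel edges can be replaced by one edge whose weight is the sum of their weights. A path of $m$ edges of weight $\lambda$, with internal vertices of degree two, can be replaced by one edge of weight
\[
\gamma_m=\frac{\lambda^m}{(1+\lambda)^m-\lambda^m}.
\]
Indeed, the path joins its ends only when all of its edges are present. Each replacement changes the weights of all connection events among the remaining vertices by a common positive factor.

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Fix $\lambda>0$, and take the word \eqref{word} with $N=5$. It has $31$ letters and uses $11$ posts. Repeat each letter $L$ times in succession. Since
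\[
(I+\lambda\Pi_t)^L=I+\beta\,\Pi_t,\qquad\beta=(1+\lambda)^L-1,
\]
the coefficient of $\gamma^{n-1}$ in Lemma~\ref{lem:path} is a fixed polynomial in $\beta$ of degree $31$. By Lemma~\ref{lem:word}, its leading coefficient is negative. Fix $L$ so large that the polynomial is negative. Then $R(\gamma)<0$ for all small $\gamma>0$. Since $\gamma_m\to0$, we can fix $m$ with $R(\gamma_m)<0$.

Let $G_0$ be the corresponding path joined to $T$, with each path edge subdivided into $m$ edges. Give every edge of $\widetilde{G_0}$ weight $\lambda$, including the vertical edges on the path, and identify the two copies of each vertex of $T$. We claim that the bunkbed inequality fails strictly for the arboreal gas on this graph.

Consider the forests that contain a vertical edge on the path, and group them according to the first vertex $x$, starting from $u$, at which this happens. Contract the edge $x_1x_2$. Exchanging the two copies of all path vertices after $x$ is then an automorphism of the graph. It preserves our class of forests, fixes $u_1$, and exchanges $v_1$ with $v_2$. So these forests contribute equally to the two sides of the inequality. This is the mirror argument of Linusson~\cite{Lin}. The remaining forests contribute a positive multiple of $R(\gamma_m)$ to the difference, which proves the claim.

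Finally, let $G_k$ be obtained from $G_0$ by attaching $k$ pendant vertices to each vertex of $T$. This is a connected simple graph, and we consider its ordinary bunkbed graph with all weights equal to $\lambda$. Each pendant vertex at $t$ gives a path of three edges between the two copies of $t$. The effect is to give the vertical edge at $t$ the weight $\lambda+k\gamma_3$.

The vertical edges at $T$ form a forest, so as $k\to\infty$ the probability that all of them are present tends to one. The connection probabilities therefore converge to those of the graph in the claim. Hence $G=G_k$ is a counterexample for all large $k$.
\end{proof}

\end{document}
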